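\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\hN}{\widehat{\mathcal{N}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\II}{\mathrm{II}}

\begin{document}
\title[Stability of noncommutative $L^p$]{Noncommutative $L^p$ structure stably encodes semifinite Jordan structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1<p<\infty$, $p\ne2$, we show that there is $\varepsilon_p>0$ with the following property. If $\M$ is a semifinite von Neumann algebra with separable predual and the Banach--Mazur distance from $L^p(\M)$ to $L^p(\N)$ is less than $1+\varepsilon_p$, then $\M$ and $\N$ are Jordan *-isomorphic. For $\II_1$ factors, every almost isometric isomorphism of $L^p$ spaces is uniformly close to an isometry. No amenability is assumed. A main step is to show that an operator on the $L^p$ space of a $\II_1$ factor which almost commutes with the right action is close to a left multiplication.
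\end{abstract}

\maketitle

\section{Introduction}

Our main result is the following Amir--Cambern theorem for noncommutative $L^p$ spaces. The Banach--Mazur distance $d(X,Y)$ is the infimum of $\|T\|\|T^{-1}\|$ over the isomorphisms $T:X\to Y$.

\begin{thm}\label{T:main}
For each $1<p<\infty$, $p\ne2$, there is $\varepsilon_p>0$ such that the following conditions are equivalent, for every semifinite von Neumann algebra $\M$ with separable predual and every von Neumann algebra $\N$:
\begin{enumerate}
\item $\M$ and $\N$ are Jordan *-isomorphic;
\item $d(L^p(\M),L^p(\N))<1+\varepsilon_p$.
\end{enumerate}
\end{thm}

Sherman \cite{S} proved, for arbitrary algebras, that (1) holds exactly when the two $L^p$ spaces are isometric. Theorem \ref{T:main} says that in the semifinite case the isometry classes are uniformly separated. For example, the factor $\M=L(\mathbb Z^2\rtimes SL_2(\mathbb Z))$ is isomorphic to its opposite and has trivial fundamental group \cite{P3}. So the $L^p$ spaces of its corners $q\M q$, $0<\tau(q)<1$, stay at distance at least $1+\varepsilon_p$ from $L^p(\M)$, even as $\tau(q)\to1$.

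The central case is that of $\II_1$ factors, and there we also locate the map. Call a linear bijection $T$ an \textbf{$\varepsilon$-isometry} if $\|T\|,\|T^{-1}\|\le1+\varepsilon$.

\begin{thm}[Stable $L^p$ Banach--Stone theorem]\label{T:BS}
Let $1<p<\infty$, $p\neq 2$, and $\delta>0$. There is $\varepsilon>0$ such that for any $\II_1$ factors $\M,\N$ with separable preduals and any $\varepsilon$-isometry $T:L^p(\M)\to L^p(\N)$, there are a unitary $w\in\N$ and a *-isomorphism or *-antiisomorphism $J$ of $\M$ onto $\N$ with
$$\|T(\xi)-wJ(\xi)\|_p\le\delta\|\xi\|_p,\qquad \xi\in L^p(\M).$$
\end{thm}

The commutative models are the theorem of Amir \cite{Am} and Cambern \cite{Ca} for $C(K)$ spaces and Alspach's theorem \cite{Al} for classical $L^p$ spaces. The noncommutative results we know of concern the endpoints $p=1,\infty$. Ricard and Roydor \cite{RR} proved stability for the completely bounded Banach--Mazur distance. Roydor \cite{Ro} treated the ordinary distance under a vanishing hypothesis on Hochschild cohomology, and that vanishing has recently been obtained for all von Neumann algebras \cite{O1}, as has Kadison--Kastler stability \cite{O2}. In another direction, Alekseev and Thom \cite{AT} proved a trace-norm stability theorem for the hyperfinite $\II_1$ factor. We use none of these results. For $1<p<\infty$ an almost isometry need not take bounded operators to bounded operators, so it does not directly give a perturbed multiplication or a pair of close algebras.

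We get norm estimates from the next theorem. Here $L_a$ and $R_a$ are left and right multiplication by $a$, and $\U(\M)$ is the unitary group.

\begin{thm}\label{T:module}
For $1<p<\infty$ there is a constant $C_p$ such that for every $\II_1$ factor $\M$ with separable predual and every bounded operator $S$ on $L^p(\M)$,
$$\inf_{a\in\M}\|S-L_a\|\le C_p\sup_{u\in\U(\M)}\|SR_u-R_uS\|.$$
\end{thm}

The case $p=2$ is due to Christensen \cite{C2}. Alaminos, Extremera, Godoy and Villena \cite{AEGV} proved estimates of this kind for injective algebras, and for maps from $L^p$ to $L^r$ with $r<p$. The case $r=p\ne2$ for noninjective algebras is not covered by their results.

The proof of Theorem \ref{T:BS} has three parts. Sherman's theorem, applied to an ultraproduct, shows that $T$ is almost multiplicative on unitaries in the $L^p$ norm. A martingale argument then produces a completely positive map, and from it an isomorphism of one factor with a large corner of the other. Finally Theorem \ref{T:module} shows that the corner is the whole algebra and that $T$ is close to an isometry. Theorem \ref{T:main} follows by localizing to finite corners and over the center.

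We do not treat the case in which both algebras have a type III summand, and our $\varepsilon_p$ is not explicit.

\section{Background}

All von Neumann algebras other than ultraproducts have separable preduals. (In Theorem \ref{T:main} this is automatic for $\N$, since $L^p(\N)$ is separable.) Traces on finite factors are normalized and written $\tau$, and $\langle\xi,\eta\rangle=\tau(\eta^*\xi)$. We write $p'$ for the conjugate exponent and $\|x\|$ for the operator norm. The letter $\omega$ is a free ultrafilter on $\mathbb N$.

By passing to adjoints, all three theorems reduce to $p\geq2$, and the case $p=2$ of Theorem \ref{T:module} is (C) below. \emph{From now on $2<p<\infty$.} We use freely that noncommutative $L^r$ spaces, $1<r<\infty$, are uniformly convex with a modulus depending only on $r$.

\begin{thm}[{Sherman \cite{S}}]\label{T:sherman}
A surjective isometry $L^p(\M)\to L^p(\N)$ between the $L^p$ spaces of arbitrary von Neumann algebras has the form $w\rho$. Here $w\in\N$ is unitary and $\rho(\varphi^{1/p})=(\varphi\circ J^{-1})^{1/p}$ for a Jordan *-isomorphism $J$ of $\M$ onto $\N$. The algebra $\M$ splits into a central summand on which $J$ is multiplicative and $\rho(x\xi y)=J(x)\rho(\xi)J(y)$, and one on which $J$ is antimultiplicative and $\rho(x\xi y)=J(y)\rho(\xi)J(x)$. Conversely, every Jordan *-isomorphism gives such an isometry.
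\end{thm}

We apply this through Raynaud's theorem \cite{Ra}. Given von Neumann algebras $\M_n$, there is a von Neumann algebra $\hM$, containing their C*-ultraproduct as a $\sigma$-weakly dense subalgebra, such that $L^r(\hM)$ is the Banach space ultraproduct of the $L^r(\M_n)$ for $1\le r<\infty$. These identifications respect products, adjoints, absolute values and powers of positive elements. In particular $\xi\mapsto|\xi^*|^p$ and $h\mapsto h^{1/p}$ are uniformly continuous on bounded subsets of $L^p$ and $L^1_+$, uniformly over all algebras. If $T_n:L^p(\M_n)\to L^p(\N_n)$ are $\varepsilon_n$-isometries and $\varepsilon_n\to0$, then their ultraproduct $T_\omega$ is a surjective isometry. We will always write it as $T_\omega=w\rho$, with Jordan isomorphism $J:\hM\to\hN$.

We need four further results.

\begin{itemize}
\item[(H)] (Haagerup \cite{H}.) If $F$ is a linear map from $\M$ to a Hilbert space which is continuous from the $\sigma$-weak to the weak topology, there are normal states $\varphi,\psi$ with $\|Fx\|^2\le\|F\|^2(\varphi(x^*x)+\psi(xx^*))$ for all $x$.
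\item[(C)] (Christensen \cite[Theorem 5.4]{C2}.) There is a universal constant $C$ such that for every $\II_1$ factor $\M$ and bounded operator $S$ on $L^2(\M)$, we have $\inf_a\|S-L_a\|\le C\sup_u\|SR_u-R_uS\|$.
\item[(G)] (Goldstein \cite{G}; see also \cite{HL}.) Let $V$ be a bounded bilinear form on a C*-algebra with $V(h,k)=0$ whenever $h,k$ are self-adjoint and $hk=0$. Then $V(x,y)=\varphi(xy)+\psi(yx)$ for some bounded functionals $\varphi,\psi$.
\item[(P)] (Popa \cite{P1,P2}.) A $\II_1$ factor $\M$ contains a hyperfinite subfactor $\R$ with $\R'\cap\M=\mathbb C$. For any such $\R$ there is a diffuse abelian von Neumann subalgebra $\A\subset\R^\omega$ which is free from $\M$ in the tracial ultrapower $\M^\omega$.
\end{itemize}

In each $\II_1$ factor we fix such an $\R$, and finite unitary groups $G_1\subset G_2\subset\cdots$ whose union generates $\R$. Averaging conjugation over $G_n$ gives the conditional expectation onto $G_n'\cap\M$, and these algebras decrease to $\mathbb C$. So
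\begin{equation}\label{E:dix}
\E_{g\in G_n}\,g^*xg\longrightarrow\tau(x)1\quad\text{in }L^r,\qquad x\in L^r(\M),\ 1\le r<\infty.
\end{equation}
For a bounded operator $S$ on $L^p(\M)$, put
\begin{equation}\label{E:avg}
\bar S(\xi)=\text{weak-}\!\lim_{n\to\omega}\E_{g\in G_n}S(\xi g)g^*.
\end{equation}
Then $\bar S$ commutes with right multiplication by each $G_n$, and hence by $\R$.

\section{Approximate module maps}

This section proves Theorem \ref{T:module}. The aim is to turn the commutator bound on $L^p$ into one on $L^2$, where (C) applies. Until the last proof of the section, $S$ is a bounded operator on $L^p(\M)$ which commutes with the right action of $\R$, and $\gamma=\sup_u\|SR_u-R_uS\|$.

\begin{lem}\label{T:row}
For any finite family $\xi_j\in L^p(\M)$,
$$\Big\|\sum S(\xi_j)S(\xi_j)^*\Big\|_{p/2}\le2\|S\|^2\Big\|\sum\xi_j\xi_j^*\Big\|_{p/2}.$$
\end{lem}

\begin{proof}
Write $\xi_j=\zeta x_j$, with $\zeta=(\sum\xi_j\xi_j^*)^{1/2}$ and $\sum x_jx_j^*\le1$. Let $k\ge0$ be a unit vector in $L^{(p/2)'}$, and apply (H) to $F(x)=k^{1/2}S(\zeta x)\in L^2$. Since $\|F(xg)\|_2=\|F(x)\|_2$ for $g\in G_n$, averaging and \eqref{E:dix} give
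$$\|F(x)\|_2^2\le\|S\|^2\|\zeta\|_p^2\big(\tau(xx^*)+\psi(xx^*)\big).$$
Sum over $x=x_j$ and take the supremum over $k$.
\end{proof}

Define a sesquilinear form on $\M^\omega$ by $\beta(\xi,\eta)=\lim_\omega\langle S\xi_n,\eta_n\rangle$. It satisfies $|\beta(\xi,\eta)|\le\|S\|\|\xi\|_p\|\eta\|_{p'}$, and $\beta(\xi a,\eta)=\beta(\xi,\eta a^*)$ for $a\in\R^\omega$. By the definition of $\gamma$, and by Lemma \ref{T:row} with H\"older's inequality, we also have
\begin{gather}
|\beta(\xi u,\eta u)-\beta(\xi,\eta)|\le\gamma\|\xi\|_p\|\eta\|_{p'},\qquad u\in\U(\M^\omega),\label{E:comm}\\
\Big|\sum\beta(\xi_j,\eta_j)\Big|\le\sqrt2\,\|S\|\,\Big\|\Big(\sum\xi_j\xi_j^*\Big)^{1/2}\Big\|_p\Big\|\Big(\sum\eta_j\eta_j^*\Big)^{1/2}\Big\|_{p'}.\label{E:row}
\end{gather}
Take $\A$ from (P). For each $n$ choose a partition of unity $e_1,\dots,e_n\in\A$ into projections of trace $1/n$.

\begin{lem}\label{T:flat}
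For $x,y\in\M$ we have $\beta(x,y)=\sum_l\beta(xe_l,ye_l)$ and
$$\limsup_n\sum_l\|xe_l\|_p\|ye_l\|_{p'}\le\|x\|_2\|y\|_2.$$
Consequently $|\beta(\xi,\eta)|\le\|S\|\|\xi\|_2\|\eta\|_2$ for all $\xi,\eta\in\M^\omega$.
\end{lem}

\begin{proof}
The first identity holds because $e_l\in\R^\omega$. Let $h=x^*x-\|x\|_2^2$. By freeness $\|e_lhe_l\|_2=\|h\|_2/n$. So for the normalized trace of the corner $e_l\M^\omega e_l$, the bounded elements $e_lhe_l$ tend to $0$ in $L^2$, hence in $L^{p/2}$. Thus $n^{1/p}\|xe_l\|_p\to\|x\|_2$, uniformly in $l$. Also
$$\|ye_l\|_{p'}\le n^{1/2-1/p'}\|ye_l\|_2=n^{-1/p'}\|y\|_2.$$
This proves the second assertion. The last one follows for $\xi,\eta\in\M$, and passes to the ultrapower.
\end{proof}

Choose a unitary $v\in\A$ with $\tau(e_lv^j)=0$ for all $l$ and all $j\ne0$, and set $v_l=e_lv$. With $t_1,\dots,t_n$ independent and uniform on the circle, consider the random element
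$$u=\sum_lt_lv_l.$$
For every value of the $t_l$, it is a Haar unitary free from $\M$. We recall that the inner product of two alternating words in centered elements of $\A$ and $\M$ is the product of the inner products of corresponding letters if the words have the same pattern, and is zero otherwise.

\begin{lem}\label{T:words}
Let $x,y\in\M$ and $m,c\in\U(\M)$, with $\tau(m)=0$. Let $W=umum\cdots muc$, with a fixed number $k\geq1$ of letters $u$. Then
$$\limsup_n|\E\,\beta(xW,yW)-\beta(x,y)|\le\gamma\|x\|_2\|y\|_2.$$
\end{lem}

\begin{proof}
Expand $W=\sum_It_{i_1}\cdots t_{i_k}a_I$, where $a_I=v_{i_1}mv_{i_2}\cdots mv_{i_k}c$. The $a_I$ are orthogonal in $L^2$, with $\|a_I\|_2^2=n^{-k}$. The multi-indices with a repeated entry form a fraction $O(1/n)$ of the total. Since $\beta$ is bounded on $L^2$, we may discard them, take the expectation, and put them back, with an error tending to $0$. The result is $\sum_\sigma B_\sigma$, the sum being over permutations $\sigma$ of $\{1,\dots,k\}$, where
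\begin{align*}
B_\sigma&=\sum_I\beta\big(xa_I,\,ya_{(i_{\sigma(1)},\dots,i_{\sigma(k)})}\big)\\
&=\E\,\beta\big(xu_1mu_2\cdots mu_kc,\ yu_{\sigma(1)}mu_{\sigma(2)}\cdots mu_{\sigma(k)}c\big)
\end{align*}
and $u_1,\dots,u_k$ are independent copies of $u$.

If $\sigma$ is the identity, averaging first over $u_1$ gives $B_\sigma=\E\sum_l\beta(xe_lb,ye_lb)$ for a random unitary $b$. By \eqref{E:comm} and Lemma \ref{T:flat},
$$\limsup_n|B_{\mathrm{id}}-\beta(x,y)|\le\gamma\|x\|_2\|y\|_2.$$

It remains to show that $B_\sigma\to0$ for every other $\sigma$. There is $r$ such that $u_{r+1}$ stands to the left of $u_r$ in the second word. Fix the other $u_i$ and average over these two. We get $\sum_j\sum_l\beta(\xi_{lj},\eta_{lj})$, where
$$\xi_{lj}=xb_1v_lmv_jb_2,\qquad\eta_{lj}=yb_3v_jb_4v_lb_5,$$
and $b_1,\dots,b_5$ are unitaries not depending on $l,j$. The projections $e_l$ and $me_jm^*$ are free and have trace $1/n$, so $\|e_lme_j\|\le2/\sqrt n$ (see \cite{VDN}). For fixed $j$, the elements $v_lme_jm^*v_l^*$ lie in orthogonal corners. Hence
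$$\Big\|\sum_l\xi_{lj}\xi_{lj}^*\Big\|\le\frac{4\|x\|^2}{n},\qquad\text{while}\qquad\sum_l\eta_{lj}\eta_{lj}^*=yb_3e_jb_3^*y^*.$$
By \eqref{E:row}, the sum over $l$ is at most $2\sqrt2\,\|S\|\|x\|\|y\|n^{-1/2-1/p'}$ in modulus. Summing over $j$ gives $B_\sigma=O(n^{1/2-1/p'})$, which tends to $0$ because $p'<2$.
\end{proof}

\begin{lem}\label{T:ends}
There is $C$, depending only on $p$, such that for $x,y\in\M$ and every unitary $m\in\M$ of trace zero,
$$|\beta(xm,ym)-\beta(x,y)|\le C\gamma\|x\|_2\|y\|_2.$$
\end{lem}

\begin{proof}
Put $z=um^*$, a Haar unitary. For $k\ge1$, the word $z^k$ has the form in Lemma \ref{T:words}. The word $z^{-k}$ is $m$ followed by a word of that form in $u^*$, and $u^*$ is built from $v^*$ as $u$ is from $v$. So, with errors whose upper limit in $n$ is at most $\gamma\|x\|_2\|y\|_2$,
\begin{equation}\label{E:ends}
\E\,\beta(xz^k,yz^k)\approx\beta(x,y),\qquad\E\,\beta(xz^{-k},yz^{-k})\approx\beta(xm,ym).
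\end{equation}
We compare the two by means of $f=z+z^2+\dots+z^K$. Note that $fz^{-K-1}=z^{-K}+\dots+z^{-1}$. The law of $u$ is invariant under multiplication by unimodular scalars, so terms involving two different powers of $z$ have expectation zero. Therefore \eqref{E:comm} gives
\begin{equation}\label{E:transfer}
\Big|\sum_{k=1}^K\E\,\beta(xz^k,yz^k)-\sum_{k=1}^K\E\,\beta(xz^{-k},yz^{-k})\Big|\le\gamma\|xf\|_p\|yf\|_{p'}.
\end{equation}
The right-hand side does not depend on $n$ or the $t_l$, since the joint distribution of $u$ and $\M$ does not.

As $f$ is a Dirichlet kernel, $\|f\|_r\le c_rK^{1-1/r}$ for $1<r<\infty$. Let $h=x^*x-\|x\|_2^2$. The alternating words $z^{-i}hz^j$, $1\le i,j\le K$, are mutually orthogonal, so $\|f^*hf\|_2=K\|h\|_2$. Also $\|f^*hf\|\le K^2\|h\|$. Thus $\|f^*hf\|_{p/2}$ is $O(K)$ if $p\le4$ and $O(K^{2-4/p})$ if $p\ge4$. In both cases it is negligible compared with $K^{2-2/p}$. Since $\|xf\|_p^2\le\|x\|_2^2\|f\|_p^2+\|f^*hf\|_{p/2}$, we get
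$$\limsup_K K^{-1/p'}\|xf\|_p\le c_p\|x\|_2.$$
Next, freeness gives $\tau(y^*yz^j)=0$ for $j\ne0$, so $\|yb\|_2=\|y\|_2\|b\|_2$ for $b\in W^*(z)$. With $1/s=1/p'-1/2$,
$$\|yf\|_{p'}\le\big\|y|f|^{p'/2}\big\|_2\big\||f|^{1-p'/2}\big\|_s=\|y\|_2\|f\|_{p'}\le c_{p'}K^{1/p}\|y\|_2.$$
Divide \eqref{E:transfer} by $K$. Let $n\to\infty$, using \eqref{E:ends}, and then let $K\to\infty$. This proves the lemma with $C=2+c_pc_{p'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:module}]
Now let $S$ be arbitrary, and let $\gamma$ be the supremum in the theorem. Below, $C$ denotes varying constants depending only on $p$. We have $\|S-\bar S\|\le\gamma$, so the commutators of $\bar S$ with the $R_u$ have norm at most $3\gamma$. By Lemmas \ref{T:flat} and \ref{T:ends}, $\bar S$ extends to a bounded operator on $L^2(\M)$, whose commutator with $R_m$ has norm at most $C\gamma$ when $\tau(m)=0$.

A unitary $u$ with finite spectrum is a product $m\cdot m^*u$ of two unitaries of trace zero: choose $m$ commuting with $u$ and of trace zero on each spectral projection. Such $u$ are norm dense in $\U(\M)$. So (C) gives $a\in\M$ for which $D=\bar S-L_a$ has norm at most $C\gamma$ on $L^2$.

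To return to $L^p$, take unit vectors $\xi\in L^p$ and $\eta\in L^{p'}$, where by density we may assume that $|\eta|$ has finite spectrum. Let $q_k$ be the spectral projection of $|\eta|$ for $[2^k,2^{k+1})$. Averaging over the unitaries $\sum\pm q_k\pm(1-\sum q_k)$ gives
$$\Big|\langle D\xi,\eta\rangle-\sum_k\langle D(\xi q_k),\eta q_k\rangle\Big|\le3\gamma.$$
Moreover
$$\|\xi q_k\|_2\|\eta q_k\|_2\le\|\xi q_k\|_p\,\tau(q_k)^{1/2-1/p}\,2^{k+1}\tau(q_k)^{1/2}\le2\|\xi q_k\|_p\|\eta q_k\|_{p'}.$$
Since $\sum\|\xi q_k\|_p^p=\sum\|q_k|\xi|^2q_k\|_{p/2}^{p/2}\le1$ and $\sum\|\eta q_k\|_{p'}^{p'}=1$, we conclude that $|\langle D\xi,\eta\rangle|\le C\gamma$.
\end{proof}

Applying the theorem to $\M^{\op}$ gives the same statement with left and right exchanged.

\section{Almost isometries on bounded elements}

In the next two sections, $o(1)$ denotes a quantity bounded by a function of $p$ and the small parameter ($\varepsilon$ or $\delta$) which tends to $0$ with that parameter. The bound never depends on the algebras, maps or vectors involved.

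Let $\M,\N$ be finite factors. A linear map $\theta:L^p(\M)\to L^p(\N)$ of norm at most $2$ is a \textbf{$\delta$-equivalence} if there is a map $u\mapsto\tilde u$ from $\U(\M)$ to $\U(\N)$ such that
$$\|\theta(u)-\tilde u\|_p\le\delta,\qquad\|\widetilde{uv}-\tilde u\tilde v\|_p\le\delta,\qquad|\tau(\tilde u)-\tau(u)|\le\delta,$$
and every unitary of $\N$ is within $\delta$ of some $\tilde u$ in $L^p$. Recall that every contraction in a finite factor is the average of two unitaries.

\begin{lem}\label{T:local}
Let $T:L^p(\M)\to L^p(\N)$ be an $\varepsilon$-isometry, where $\M,\N$ are semifinite factors and $\varepsilon$ is small. Let $e\in\M$ be a nonzero finite projection. There are a nonzero finite projection $f\in\N$ and a partial isometry $v\in\N$ such that
$$\theta(\xi)=\frac{\|f\|_p}{\|e\|_p}\,fv^*T(\xi)f$$
is an $o(1)$-equivalence from $e\M e$ to $f\N f$ or to $(f\N f)^{\op}$. If $\M$ is finite and $e=1$, then $\N$ is finite, and we may take $f=1$ and $v$ unitary.
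\end{lem}

\begin{proof}
It suffices to consider sequences $T_n$, $e_n$ with $\varepsilon_n\to0$ and to prove the conclusion with errors tending to $0$ along $\omega$. Let $\varphi$ be the normal state of $\hM$ given by the densities $e_n/\Tr(e_n)$, and let $s$ be its support. The state $\varphi$ is tracial on the corner defined by $(e_n)$, so $s$ is central in that corner. The map $(x_n)\mapsto(x_n)s$ identifies $s\hM s$ with the tracial ultraproduct of the $e_n\M_ne_n$, which is a factor. So $J$ restricts to an isomorphism or antiisomorphism of $s\hM s$ onto $s'\hN s'$, where $s'=J(s)$. The state $\psi=\varphi\circ J^{-1}$ has support $s'$ and is tracial on this factor, and
\begin{equation}\label{E:corner}
T_\omega(x\varphi^{1/p})=wJ(x)\psi^{1/p},\qquad x\in s\hM s.
\end{equation}

Represent $\psi$ by states $\psi_n$ with densities $h_n$. We show that $h_n$ is close to a multiple of a projection. Let $\lambda_n$ be a median of $\log h_n$ in the state $\psi_n$, and let $b_n$ be $\log h_n-\lambda_n$ truncated to $[-1,1]$. For $t\ge0$ we have $\min(2,2|\log t|)\le4|t-1|$. Apply the joint functional calculus of left and right multiplication by $h_n$ on $L^2(\N_n)$ to obtain
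$$\|(b_ny-yb_n)h_n^{1/2}\|_2\le4\|h_n^{1/2}y-yh_n^{1/2}\|_2,\qquad y\in\N_n.$$
The same inequality holds for $b=(b_n)$, $\psi^{1/2}$ and $y$ in the C*-ultraproduct, and then for all $y\in\hN$ by Kaplansky's density theorem. Its right-hand side vanishes for $y\in s'\hN s'$. Also $b$ commutes with $\psi^{1/2}$, hence with $s'$. So $bs'$ is central in $s'\hN s'$ and is a scalar, which is $0$ by the choice of $\lambda_n$. Therefore $\log h_n-\lambda_n\to0$ in $\psi_n$-probability. Taking spectral projections $f_n$ of $\log h_n$ for suitable shrinking intervals around $\lambda_n$, we get
$$\|h_n-f_n/\Tr(f_n)\|_1\to0.$$
Thus $s'\hN s'$ is the tracial ultraproduct of the $f_n\N_nf_n$.

Let $v_n$ be the partial isometry in the polar decomposition of $T_n(e_n)$, and let $v=(v_n)$. By \eqref{E:corner}, $vs'=ws'$, and hence $v^*ws'=s'$. So \eqref{E:corner} says that $\|\theta_n(x_n)-y_n\|_p\to0$, for the normalized trace, whenever $(x_n)$ is bounded and $(y_n)$ is a bounded sequence representing $J((x_n)s)$. Unitaries in a tracial ultraproduct lift to sequences of unitaries. Choose $\tilde u$ within $\varepsilon_n$ of being a nearest unitary to $\theta_n(u)$. The required properties now hold uniformly, because $J$ is a trace-preserving isomorphism or antiisomorphism of the two tracial ultraproducts.

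Suppose finally that the $\M_n$ are finite and $e_n=1$. Then $\varphi$ is a trace on all of $\hM$, so $\psi$ is a trace on $\hN$, and $\sup_u\|uh_nu^*-h_n\|_1\to0$. Some unitary exchanges subprojections of $f_n$ and $1-f_n$ of trace $\min(\Tr f_n,\Tr(1-f_n))$. Hence $\Tr(1-f_n)/\Tr(f_n)\to0$. So $\N_n$ is finite for $\omega$-almost all $n$, and we may replace $f_n$ by $1$ and extend $v_n$ to a unitary.
\end{proof}

The unitary group of $\M$ need not have an invariant mean, so we cannot correct an equivalence by averaging over it. We use a martingale instead.

\begin{lem}\label{T:cp}
Let $\theta$ be a $\delta$-equivalence from a $\II_1$ factor $\M$ to a finite factor $\N$. There is a completely positive map $\alpha:\M\to L^{p/2}(\N)$ with $\|\alpha(x)\|_{p/2}\le4\|x\|_p$ for all $x$, and $\|\alpha(u)-\tilde u\|_{p/2}=o(1)$ for $u\in\U(\M)$.
\end{lem}

\begin{proof}
For $a,b\in\U(\M)$ define a sesquilinear map $\M\times\M\to L^{p/2}(\N)$ by
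$$K_{a,b}(x,y)=\tilde a^*\theta(axb)\theta(ayb)^*\tilde a.$$
Let $\mathcal K$ be the closed convex hull of these maps for pointwise weak convergence. It is compact, and it is invariant under $K\mapsto K(\cdot\,g,\cdot\,g)$ for $g\in\U(\M)$. Each $K\in\mathcal K$ is positive definite, meaning that all matrices $[K(x_i,x_j)]$ are positive, and satisfies
$$\|K(x,y)\|_{p/2}\le4\|x\|_p\|y\|_p,\qquad\|K(u,1)-\tilde u\|_{p/2}=o(1).$$
It is enough to find $K\in\mathcal K$ such that $K(x,y)$ depends only on $xy^*$, and to put $\alpha(x)=K(x,1)$.

First we find $K\in\mathcal K$ with $K(u,u)=K(1,1)$ for all unitaries $u$. Let $F\subset\U(\M)$ be a finite set containing $1$. Let $u_1,\dots,u_N$ be independent and uniform on $F$, and set
$$Y_k=\E\big[\theta(u_1\cdots u_N)\theta(u_1\cdots u_N)^*\,\big|\,u_1,\dots,u_k\big].$$
This is a martingale in the uniformly convex space $L^{p/2}(F^N;L^{p/2}(\N))$. Its norms increase and are at most $4$, so $\|Y_k\|-\|Y_{k-1}\|\le4/N$ for some $k$. Since $\|Y_k+Y_{k-1}\|\ge2\|Y_{k-1}\|$, uniform convexity bounds $\|Y_k-Y_{k-1}\|$ by a quantity $\kappa_N$ which tends to $0$ as $N\to\infty$. Fix values of $u_1,\dots,u_{k-1}$ for which the conditional $L^{p/2}$ norm of $Y_k-Y_{k-1}$ is at most $\kappa_N$. Let $a$ be their product, and put $K=\E\,K_{a,u_{k+1}\cdots u_N}\in\mathcal K$. Then $Y_k=\tilde aK(u_k,u_k)\tilde a^*$, so
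$$\max_{u\in F}\|K(u,u)-K(1,1)\|_{p/2}\le2|F|^{2/p}\kappa_N.$$
Let $N\to\infty$, and then let $F$ increase. Compactness of $\mathcal K$ gives the desired $K$.

If $e,f$ are orthogonal projections, take $u=\lambda e+\mu f+(1-e-f)$ with $|\lambda|=|\mu|=1$. The coefficient of $\lambda\bar\mu$ in the constant function $K(u,u)$ is $K(e,f)$, so $K(e,f)=0$. By spectral approximation, $K(h,k)=0$ for self-adjoint $h,k$ with $hk=0$. Hence (G) gives, for each continuous functional $\ell$ on $L^{p/2}(\N)$, bounded functionals $\varphi,\psi$ on $\M$ with
$$\ell(K(xg,yg))=\varphi(xy^*)+\psi(g^*y^*xg),\qquad g\in\U(\M).$$
By Dixmier's averaging theorem, there is a net of finitely supported probability measures on $\U(\M)$ for which the averages of $g^*xg$ converge in norm to $\tau(x)1$, for every $x$. Let $K'\in\mathcal K$ be a cluster point of the corresponding averages of $K(\cdot\,g,\cdot\,g)$. Then $\ell(K'(x,y))=\varphi(xy^*)+\psi(1)\tau(xy^*)$. So $K'(x,y)$ depends only on $xy^*$.
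\end{proof}

The next proof uses Christensen's device \cite{C1} of averaging a projection in a semifinite algebra.

\begin{prop}\label{T:stable}
Let $\theta$ be a $\delta$-equivalence from a $\II_1$ factor $\M$ to a finite factor $\N$, with $\delta$ small. Then $\N$ is of type $\II_1$. One of the two factors can be identified with a corner of the other, by a projection of trace $1-o(1)$, in such a way that $\|\tilde u-u\|_p=o(1)$ in the larger algebra, for all $u\in\U(\M)$.
\end{prop}

\begin{proof}
Take $\alpha$ from Lemma \ref{T:cp}. Separation and completion of $\M\otimes\N$ for
$$\langle x\otimes y,x'\otimes y'\rangle=\tau(y'^*\alpha(x'^*x)y)$$
gives a Hilbert $\M$--$\N$ bimodule $\mathcal H$. Both actions are normal, the left one because $\alpha$ is continuous for $\|\cdot\|_p$. Call a vector $\xi$ \emph{good} if the functionals $x\mapsto\langle x\xi,\xi\rangle$ and $y\mapsto\langle\xi y,\xi\rangle$ are within $o(1)$ of the traces in norm, and $\|u\xi-\xi\tilde u\|=o(1)$ for all $u$. The vector $1\otimes1$ is good. So is any vector within $o(1)$ of a good one.

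We claim that $\mathcal H$ has a sub-bimodule with $\dim_\N\le1+o(1)$ which contains a good vector. Let $\xi$ be good, with $\langle\xi y,\xi\rangle=\tau(hy)$. The formula $V(h^{1/2}y)=\xi y$ defines a right $\N$-linear partial isometry $V:L^2(\N)\to\mathcal H$. The vector $\xi_0=V1$ is within $\|1-h^{1/2}\|_2=o(1)$ of $\xi$. Let $\mathcal B$ be the commutant of the right action, with the trace $\Tr$ given by $\dim_\N$. Every bounded right $\N$-linear map $X:L^2(\N)\to\mathcal H$ satisfies $\Tr(XX^*)=\|X1\|^2$. Taking $X=uV-VL_{\tilde u}$, we see that the projection $P=VV^*$ satisfies
$$\Tr P\le1,\qquad\|uPu^*-P\|_{2,\Tr}\le2\|u\xi_0-\xi_0\tilde u\|=o(1).$$
Let $b$ be the element of least norm in the closed convex hull of $\{uPu^*\}$ in $L^2(\mathcal B)$. It commutes with $\M$, lies between $0$ and $1$, and is within $o(1)$ of $P$. Its spectral projection $P_1$ for $[1/2,1]$ satisfies
$$\|P_1-b\|_{2,\Tr}\le2\|b-b^2\|_{2,\Tr}\le6\|b-P\|_{2,\Tr}.$$
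So $\Tr P_1\le1+o(1)$ and $\|P_1\xi_0-\xi_0\|\le\|P_1-P\|_{2,\Tr}=o(1)$. The sub-bimodule $P_1\mathcal H$ proves the claim.

Every $v\in\U(\N)$ is close to some $\tilde u$, and then $\|\xi v-u\xi\|=o(1)$ for good $\xi$. So we may repeat the argument inside $P_1\mathcal H$ with the sides exchanged. We obtain a bimodule $\mathcal H_0$, containing a good vector $\xi$, with both dimensions at most $1+o(1)$. The commutant $\mathcal B_0$ of $\N$ on $\mathcal H_0$ is a finite factor containing $\M$. So $\mathcal B_0$ and $\N$ are of type $\II_1$, and
$$[\mathcal B_0:\M]=\dim_\M\mathcal H_0\cdot\dim_\N\mathcal H_0<2.$$
By Jones' theorem \cite{J}, an index less than $2$ equals $1$. So $\mathcal B_0=\M$, and the two dimensions are reciprocal. In particular each is $1+o(1)$.

If $\dim_\M\mathcal H_0\le1$, we may identify $\mathcal H_0=L^2(\M)q$ and $\N=q\M q$, with $\tau(q)=1-o(1)$. Since $\|\xi\xi^*-1\|_1=o(1)$, the vector $\xi$ is within $o(1)$ of a unitary $c\in\M$. Hence $\|u-c\tilde uc^*\|_2=o(1)$. The same holds in $L^p$, since these elements are contractions. It remains to conjugate the corner by $c$. If $\dim_\N\mathcal H_0\le1$, then $\mathcal H_0=qL^2(\N)$ and $\M=q\N q$, and the argument is the same.
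\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:BS}}

We begin with Theorem \ref{T:BS}. Multiply $T$ by a unitary and, if necessary, replace $\N$ by $\N^{\op}$. By Lemma \ref{T:local}, $T$ is then an $o(1)$-equivalence, and Proposition \ref{T:stable} applies. If $\M$ is the smaller factor, we pass to $T^{-1}$. This is harmless: each $v\in\U(\N)$ is close to some $\tilde u$, so $T^{-1}(v)$ is close to $u$, hence to $v$. Using the trace of the larger factor to define both norms changes them by a factor $1+o(1)$. We have thus reduced to the following situation, with $\delta=o(1)$:
\begin{equation}\label{E:setup}
\begin{gathered}
T:L^p(\M)\to qL^p(\M)q\text{ is a $\delta$-isometry},\\
\|T(x)-x\|_p\le\delta\|x\|\quad\text{for }x\in\M.
\end{gathered}
\end{equation}
We must show that $q=1$ and that $T$ is close to $L_aR_b$ for some unitaries $a,b$. The difficulty is that \eqref{E:setup} says nothing directly about unit vectors of small support. The next lemma shows that $T$ nearly fixes most translates of any vector.

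Let $\mathcal D$ be the dense subset of the unit sphere of $L^p(\M)$ consisting of those $\xi$ for which $|\xi^*|$ has finite spectrum. For $\xi\in\mathcal D$, let $p_k$ be the spectral projection of $|\xi^*|$ for $[2^k,2^{k+1})$. Let $s=\sum\pm p_k\pm(1-\sum p_k)$, with independent random signs. The law of $s$ depends only on $\xi\xi^*$.

\begin{lem}\label{T:typical}
Under \eqref{E:setup}, for $\xi\in\mathcal D$,
$$\limsup_{l,n\to\infty}\ \E_{u\in G_l}\E_s\E_{g\in G_n}\|T(us\xi g)-us\xi g\|_p=o(1).$$
\end{lem}

\begin{proof}
Let $D=T-\mathrm{id}$. As a map from $\M$ to $L^2(\M)$ it has norm at most $\delta$. By (H) and \eqref{E:dix},
$$\limsup_{l,n}\E_u\E_g\|D(uxg)\|_2^2\le2\delta^2\|x\|_2^2,\qquad x\in\M.$$
Put $\xi^\sharp=|\xi^*|^{p-2}\xi$, a unit vector of $L^{p'}$ with $\langle\xi,\xi^\sharp\rangle=1$. Write $\eta=us\xi g$ and $\eta^\sharp=us\xi^\sharp g$. Then
$$\E_s\langle D\eta,\eta^\sharp\rangle=\sum_k\langle D(up_k\xi g),up_k\xi^\sharp g\rangle,$$
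and
$$\sum_k\|p_k\xi\|_2\|p_k\xi^\sharp\|_2\le\sum_k2^{(k+1)p}\tau(p_k)\le2^p.$$
So for large $l,n$ the mean of $\operatorname{Re}\langle T\eta,\eta^\sharp\rangle$ is at least $1-2^{p+1}\delta$. This random variable never exceeds $1+\delta$, so it is $1-o(1)$ with probability $1-o(1)$. On that event $\|T\eta+\eta\|_p\ge2-o(1)$, and uniform convexity gives $\|T\eta-\eta\|_p=o(1)$.
\end{proof}

\begin{lem}\label{T:sides}
Under \eqref{E:setup}, for unit vectors $\eta\in L^p(\M)$ and $u,c\in\U(\M)$,
\begin{equation}\label{E:left}
\|T(u\eta c)-T(u\eta)c\|_p=\|T(\eta c)-T(\eta)c\|_p+o(1).
\end{equation}
If $q=1$, then also
\begin{equation}\label{E:right}
\|T(u\eta c)-uT(\eta c)\|_p=\|T(u\eta)-uT(\eta)\|_p+o(1).
\end{equation}
\end{lem}

\begin{proof}
Take a sequence of maps satisfying \eqref{E:setup} with $\delta_n\to0$. Here $\hN=q\hM q$, where $q=(q_n)$. Suppose we know that $J$ is multiplicative. Then $T_\omega(u\xi)=u'T_\omega(\xi)$ for the unitary $u'=wJ(u)w^*$ of $q\hM q$, and $T_\omega(\xi c)=T_\omega(\xi)J(c)$. Both identities then hold exactly for $T_\omega$, which proves the lemma.

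So suppose that $J$ is antimultiplicative on a nonzero central summand. Let $\eta=(\eta_n)$ be a unit vector in that summand, with $\eta_n\in\mathcal D$, and put $h_n=|\eta_n^*|^p$. By Lemma \ref{T:typical} and \eqref{E:dix}, we can choose $l_n$ and unitaries $g_n$ so that, with $u$ uniform on $G_{l_n}$,
$$\E_u\E_s\|T_n(us\eta_ng_n)-us\eta_ng_n\|_p\to0,\qquad\|\E_u\,uh_nu^*-1\|_1\to0.$$
For every sequence of unitaries $a=(a_n)$ we have $T_\omega(a\eta g)=T_\omega(\eta g)J(a)$. Hence $|T_n(a_n\eta_ng_n)^*|^p$ is asymptotic to $k_n=|T_n(\eta_ng_n)^*|^p$ in $L^1$, uniformly in $a_n$. As $s$ commutes with $h_n$, it follows that
$$\E_u\|uh_nu^*-k_n\|_1\to0.$$
Therefore $\|k_n-1\|_1\to0$, and then $\|h_n-1\|_1\to0$. So $\eta$ is represented by a sequence of unitaries. By \eqref{E:setup}, $T_\omega$ fixes $a\eta$ for each sequence of unitaries $a$. This gives $a\eta=\eta J(a)$, and so
$$ab\eta=a\eta J(b)=\eta J(a)J(b)=\eta J(ba)=ba\eta.$$
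Choosing $a_n$ and $b_n$ to anticommute, we get $\eta=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BS}]
Assume \eqref{E:setup}, and let $S=\bar T$ be defined by \eqref{E:avg}. Take $\xi\in\mathcal D$, $m\in\U(\M)$, $g\in G_n$ and $g'\in G_{n'}$. Apply \eqref{E:left} with $\eta=\xi g'$, $c=g'^*mg$, and the unitary $us$ on the left. This gives
\begin{multline*}
\|T(\xi mg)g^*-T(\xi g')g'^*m\|_p=\|T(\eta c)-T(\eta)c\|_p\\
\le\|T(us\xi mg)-us\xi mg\|_p+\|T(us\xi g')-us\xi g'\|_p+o(1).
\end{multline*}
The same $s$ serves for $\xi$ and $\xi m$. Average over all variables, use Lemma \ref{T:typical}, and let $n'\to\omega$. We obtain
\begin{equation}\label{E:key}
\limsup_n\ \E_{g\in G_n}\|T(\xi mg)g^*-S(\xi)m\|_p=o(1).
\end{equation}
It follows that $\|S(\xi m)-S(\xi)m\|_p=o(1)$ and $\|S\xi\|_p=1+o(1)$.

By Theorem \ref{T:module}, $\|S-L_a\|=o(1)$ for some $a\in\M$. Since $S=L_qS$, we may assume $a=qa$. Now $\|a\xi\|_p=1+o(1)$ for all unit vectors $\xi$, so the spectrum of $|a|$ is within $o(1)$ of $1$. As $\M$ is finite, $a$ is invertible. Hence $q=1$, and we may replace $a$ by the unitary in its polar decomposition.

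By \eqref{E:setup}, $\|S(1)-1\|_p\le\delta$, so $\|a-1\|_p=o(1)$. Thus $T_1=L_{a^*}T$ again satisfies \eqref{E:setup}, with a parameter $o(1)$. By \eqref{E:key},
$$\limsup_n\E_{g\in G_n}\|T_1(\xi g)-\xi g\|_p=o(1),\qquad\xi\in\mathcal D.$$
Apply this to $\xi$ and to $u\xi$, where $u\in\U(\M)$, and use \eqref{E:right} for $T_1$:
$$\|T_1(u\xi)-uT_1(\xi)\|_p\le\limsup_n\E_{g\in G_n}\|T_1(u\xi g)-uT_1(\xi g)\|_p+o(1)=o(1).$$
Theorem \ref{T:module} for the opposite algebra gives $\|T_1-R_b\|=o(1)$ for some $b$, which as before may be taken unitary. So $T$ is within $o(1)$ of the isometry $\xi\mapsto(ab)(b^*\xi b)$. Undoing the reductions gives the theorem.
\end{proof}

\bigskip

For Theorem \ref{T:main} it remains to deal with infinite factors and with centers.

\begin{lem}\label{T:factors}
If $\M,\N$ are semifinite factors and there is an $\varepsilon$-isometry of $L^p(\M)$ onto $L^p(\N)$ with $\varepsilon$ small, then $\M$ is isomorphic to $\N$ or to $\N^{\op}$.
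\end{lem}

\begin{proof}
If both factors are of type I, compare the dimensions of the $L^p$ spaces. Otherwise we may assume that $\M$ is of type II. By Lemma \ref{T:local} and Proposition \ref{T:stable}, $\N$ is of type II, and $\M\,\bar\otimes\,B(\ell^2)$ is isomorphic to $\N\,\bar\otimes\,B(\ell^2)$ or to its opposite. By the last assertion of Lemma \ref{T:local}, applied in both directions, the factors are both infinite or both finite. In the first case we are done, and the second is Theorem \ref{T:BS}.
\end{proof}

\begin{lem}\label{T:center}
Let $T:L^p(\M)\to L^p(\N)$ be an $\varepsilon$-isometry, with $\M$ semifinite and $\varepsilon$ small. For each central projection $z'\in\N$ there is a central projection $z\in\M$ with $\|T^{-1}L_{z'}T-L_z\|=o(1)$.
\end{lem}

\begin{proof}
Let $P=T^{-1}L_{z'}T$. In any ultraproduct with $\varepsilon_n\to0$, Theorem \ref{T:sherman} shows that $P$ becomes multiplication by a central projection. Hence $P$ commutes up to $o(1)$ with all $L_uR_v$, for $u,v$ unitary.

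Consider maximal abelian subalgebras $\A\subset\M$ on which the trace is semifinite. Every orthogonal family of finite projections lies in some such $\A$, and every positive element of $L^p(\M)$ lies in some such $L^p(\A)$. Average $P$ over the left and right actions of the abelian group $\U(\A)$. The result is within $o(1)$ of $P$ and is $\A$-bimodular. It therefore preserves $L^p(\A)$ and acts there as multiplication by an almost idempotent element of $\A$. So there are projections $z_\A\in\A$ and a number $\kappa=o(1)$ with
\begin{equation}\label{E:masa}
\|P\xi-z_\A\xi\|_p\le\kappa\|\xi\|_p,\qquad\xi\in L^p(\A).
\end{equation}
We may assume that $\kappa<1/5$ and that $\kappa$ also bounds the commutators above.

Call a nonzero finite projection $e$ \emph{$\lambda$-null} if $\|Pe\|_p\le\lambda\|e\|_p$, and \emph{$\lambda$-full} if $\|Pe-e\|_p\le\lambda\|e\|_p$. We have three facts.
\begin{enumerate}
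\item[(a)] Each nonzero finite projection majorizes one that is $\kappa$-null or $\kappa$-full, by \eqref{E:masa}.
\item[(b)] A projection equivalent to a $\kappa$-full one is $2\kappa$-full, since equivalent finite projections are unitarily equivalent.
\item[(c)] A finite projection $e$ which is an orthogonal sum of $\lambda$-null projections $e_i$ is $(\lambda+2\kappa)$-null, and likewise for full. Indeed, if $\A$ contains all the $e_i$, then $\|z_\A e_i\|_p\le(\lambda+\kappa)\|e_i\|_p$; add the $p$th powers and use \eqref{E:masa}.
\end{enumerate}
Call a nonzero finite projection \emph{pure} if it majorizes no $\kappa$-null projection. Let $z$ be the supremum of the central supports of the pure projections. We claim that $z_\A=z$ for every $\A$.

Suppose $e\in\A$ is a nonzero finite projection under $z(1-z_\A)$. It is $\kappa$-null by \eqref{E:masa}. By comparison of projections, (a) and (b), each nonzero subprojection of $e$ majorizes a $2\kappa$-full projection. By exhaustion and (c), $e$ is $4\kappa$-full, which contradicts $5\kappa<1$. Suppose instead that $e\in\A$ is a nonzero finite projection under $(1-z)z_\A$. It is $\kappa$-full. None of its subprojections is pure, so $e$ is a sum of $\kappa$-null projections and is $3\kappa$-null. This is again a contradiction, and the claim follows.

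So \eqref{E:masa} holds with $z$ in place of $z_\A$ for all positive $\xi$, and $\|P-L_z\|\le4\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The implication (1) $\to$ (2) is part of Theorem \ref{T:sherman}. For the converse, let $T$ be an $\varepsilon$-isometry with $\varepsilon$ small.

Apply Lemma \ref{T:center} with $\N z'$ the type III summand of $\N$. Sufficiently close idempotents are similar, so $L^p(\N z')$ is isomorphic to $L^p(\M z)$. Huang and Sukochev \cite[Corollary 1.2]{HS} proved that for $p\ne2$ the $L^p$ space of a nonzero type III algebra is not isomorphic to that of a semifinite algebra. So $z'=0$, and $\N$ is semifinite.

Lemma \ref{T:center} now applies to both $T$ and $T^{-1}$. Distinct central projections are at distance $1$ as operators on $L^p$. So $z$ and $z'$ determine each other, and the correspondence is a bijection preserving products and complements. We use it to identify the two centers. Then $\|L_sTL_s-T\|=o(1)$ for all central symmetries $s$. After averaging over this abelian group, we may assume that $T$ commutes with every central projection. It is still an $o(1)$-isometry.

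Write $\M=\int^\oplus\M_x\,d\mu$ and $\N=\int^\oplus\N_x\,d\mu$ over the common center, with semifinite factors as fibers, and disintegrate the traces. The $L^p$ spaces consist of the $p$-integrable measurable fields of $L^p$ vectors. Since $T$ commutes with indicator functions, for each $\xi\in L^p(\M)$ we have
$$(1+o(1))^{-1}\|\xi(x)\|_p\le\|(T\xi)(x)\|_p\le(1+o(1))\|\xi(x)\|_p\quad\text{a.e.}$$
Apply this to a countable dense $\mathbb Q(i)$-subspace of $L^p(\M)$. Its values, and those of its image, are dense in almost every fiber. We obtain an $o(1)$-isometry of $L^p(\M_x)$ onto $L^p(\N_x)$ for almost every $x$. By Lemma \ref{T:factors}, $\M_x$ is isomorphic to $\N_x$ or to $\N_x^{\op}$ almost everywhere.

The set where $\M_x\cong\N_x$ is analytic, hence measurable. Measurable fields of von Neumann algebras which are isomorphic almost everywhere have isomorphic direct integrals \cite[Section IV.8]{T}. We get a *-isomorphism over this set and a *-antiisomorphism over its complement. Their direct sum is a Jordan *-isomorphism of $\M$ onto $\N$.
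\end{proof}

\section{Remarks on the proof}

\S 1. Proposition \ref{T:stable} cannot by itself show that the two factors are isomorphic. For $\tau(q)$ close to $1$, compression by $q$ is an $o(1)$-equivalence from $\M$ to $q\M q$. The corner is detected only by vectors of small support, and it is Theorem \ref{T:module} that assembles the action of $T$ on all such vectors into a single multiplier.

\bigskip

\S 2. Random walks on unitary groups have served as a substitute for amenability in the work of Das and Peterson \cite{DP} and in the proof of Kadison--Kastler stability \cite{O2}. The latter paper also combines Popa's independence theorem with randomized words in free projections, to estimate commutators on Hilbert space. In Lemma \ref{T:words} the permuted words disappear for a reason specific to $L^p$, namely $p'<2$. In Lemma \ref{T:cp} we need only the smallness of one martingale increment, which is available because $L^{p/2}$ is uniformly convex.

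\bigskip

\S 3. The constant in Theorem \ref{T:module} is effective. The dependence of $\varepsilon$ on $\delta$ in Theorem \ref{T:BS} is not, because Lemmas \ref{T:local} and \ref{T:sides} pass through ultraproducts. It would be interesting to know whether $\delta$ can be taken linear in $\varepsilon$.

\bigskip

\S 4. The trace is used essentially in Section 3, and again in Lemma \ref{T:cp}, where it is unaffected by the random walk. We do not know whether Theorems \ref{T:main}, \ref{T:BS} and \ref{T:module} hold for type III factors.

\end{document}
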